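# Normality and rational singularities of affine zastava and Uhlenbeck spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple simply connected complex group. We prove that the affine zastava spaces of $G$ are normal with rational singularities, determine when they are Gorenstein, and compute the characters of their coordinate rings. This proves the affine conjecture of Braverman and Finkelberg. We deduce that the Uhlenbeck space of framed $G$-bundles on the plane, and all its parabolic versions, are normal with rational singularities. This answers a question of Braverman, Finkelberg and Gaitsgory.

## 1. Introduction

### 1.1. Previous results

Braverman and Finkelberg proved that zastava spaces of finite type are normal. In simply laced type they also proved that these spaces are Gorenstein with canonical singularities, and that their characters satisfy the fermionic recursion [BF14, Theorems 1.2 and 1.5]. They conjectured both theorems for all untwisted affine Lie algebras [BF14, §1.10], and proved them in affine type $A$. Rational singularities in non-simply-laced finite type were proved in [BF17, Proposition 5.2]. Kato [Ka18, Ka21] extended the finite-type theory to Schubert subvarieties and to positive characteristic.

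Affine zastava spaces are built from the Uhlenbeck spaces $\mathcal U_G^k$ of [BFG]. The normality of $\mathcal U_G^k$ is left open in the introduction of that paper. For $SL_N$ it is a quiver variety, hence normal [CB]. Choy [Ch] studied the ADHM models for orthogonal groups.

Much more is known about Coulomb branches. They are normal and their characters are given by monopole formulas [BFN, NW]. They have symplectic singularities [Be]. Muthiah and Weekes [MW] recently expressed the limit character of the Coulomb branch zastava spaces through Kac polynomials; see also [JN]. However, the identification of these models with affine zastava spaces in [BFN, §3(vi)] assumes that the latter are normal. To my knowledge, the conjecture of [BF14] has remained open outside type $A$, and the question of [BFG] has remained open for general $G$.

### 1.2. Results

All spaces are taken over $\mathbb C$ with their reduced structure. Let $I\ni0$ be the vertex set of the untwisted affine Dynkin diagram of $G$, with a fixed total order. Let $e_i,h_i,f_i$ be the Chevalley generators. For $i\ne j$ define $m_{ij}\geq0$ by
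$$[h_j,e_i]=-m_{ij}e_i .$$

For $J\subset I\setminus\{0\}$ and $\theta=(a_i)\in\mathbb N^{I\setminus J}$, let $\mathcal U_J^\theta$ be the parabolic Uhlenbeck space of [BFG], recalled in §2. For $J=\emptyset$ it is the affine zastava space $Z^\theta$. For $J=I\setminus\{0\}$ it is $\mathcal U_G^{a_0}$. Its coordinate ring is graded by a torus with coordinates $q$ and $z_i$, $i\in I$.

Put $(q)_n=\prod_{k=1}^n(1-q^k)$. For a partition $\mu$ with $n_k$ parts equal to $k$, put $b(\mu)=\prod_{k\geq1}(q)_{n_k}$. For a tuple of partitions $\lambda=(\lambda^i)_{i\in I}$, put $z^{|\lambda|}=\prod_i z_i^{|\lambda^i|}$ and
$$\deg\lambda=\sum_i\sum_{r,s}\min(\lambda^i_r,\lambda^i_s)-\sum_{i<j}\sum_{r,s}\min(m_{ij}\lambda^i_r,\ m_{ji}\lambda^j_s).$$
Define
$$H_{J,\theta}=\sum_\lambda\frac{z^{|\lambda|}q^{\deg\lambda}}{\prod_{i\in I}b(\lambda^i)\ \prod_{i\notin J}(q)_{a_i-\operatorname{len}(\lambda^i)}},$$
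where $\lambda^i$ has at most $a_i$ parts for $i\notin J$ and is unrestricted for $i\in J$. Write $H_\alpha=H_{\emptyset,\alpha}$.

**Theorem A.** *Let $G$ be arbitrary and $\alpha=(a_i)\in\mathbb N^I$.*

1. *$Z^\alpha$ is normal and has rational singularities. In particular it is Cohen–Macaulay.*
2. *$Z^\alpha$ is Gorenstein if and only if it is $\mathbb Q$-Gorenstein, if and only if $m_{ij}=m_{ji}$ whenever $a_ia_j\neq0$. In that case its singularities are canonical.*
3. *The character of $\mathbb C[Z^\alpha]$ is $H_\alpha$. For simply laced $G$ it satisfies the fermionic recursion*
$$H_\alpha=\sum_{0\le\beta\le\alpha}\frac{q^{(\beta,\beta)/2}z^\beta}{(q)_{\alpha-\beta}}H_\beta,\qquad (q)_\gamma=\prod_i(q)_{\gamma_i}.$$

**Theorem B.** *For all $G$, $J$ and $\theta$, the variety $\mathcal U^\theta_J$ is normal and has rational singularities. If $\Phi_J^+$ is the set of positive roots supported on $J$, then*
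$$\operatorname{ch}\mathbb C[\mathcal U_J^\theta]=H_{J,\theta}\prod_{\gamma\in\Phi_J^+}\prod_{k\ge1}(1-q^kz^\gamma).$$
*The Uhlenbeck space $\mathcal U_G^k$ is Gorenstein and has symplectic singularities.*

Theorem A contains the conjecture of [BF14]. As in [BF14, Corollary 6.3], the affine $J$-function is understood as the character of the coordinate ring. Theorem B gives the character of $\mathbb C[\mathcal U_G^k]$ for every simple group and every instanton number. The case $a_0=0$ is of finite type, and I do not claim it as new.

### 1.3. Method

The main new step is normality. We construct inclusions
$$\mathcal A_\alpha\subset\mathbb C[Z^\alpha]\subset R_\alpha,$$
where $\mathcal A_\alpha$ has explicit geometric generators and $R_\alpha$ is visibly normal. We then prove $\mathcal A_\alpha=R_\alpha$. In simply laced type this is a dimension count as $\alpha\to\infty$. In the Kac polynomial $q+\operatorname{rk}G$ of an imaginary root, Plücker coordinates account for the constant term, and functions coming from jumping lines account for the term $q$. The other types follow by folding.

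Several ingredients are borrowed. The ring $R_\alpha$ and its generators are modelled on Coulomb branches and their minuscule monopole operators [BFN, We]. The restriction maps and the appearance of Hua's formula in the limit are in [MW]. The balanced unfolding in §6 appears in [BFN, §4] and [NW, §3]. Approximating a graded ring in low degrees is the idea of [BF14, §2]. No theorem about Coulomb branches is used below.

## 2. The spaces and their functions

Sections 2.1 and 2.2 list the geometric facts we use. They are standard properties of Kashiwara's flag scheme and foundational results of [BFG, §§2–10]. Summaries are in [BFK] and [Nak, §2].

### 2.1. The flag scheme

Let $N\subset G[[s]]$ be the preimage of a maximal unipotent subgroup of $G$. This pro-unipotent group is topologically generated by the subgroups $x_i(c)=\exp(ce_i)$. Let $\chi_i:N\to\mathbb G_a$ be the homomorphism with $\chi_i(x_j(c))=\delta_{ij}c$, and put $N^i=\ker\chi_i$.

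The Kashiwara flag scheme $\mathcal B$ has a base point $o$ and an open cell $No\cong N$. The complement of this cell is the union of the $N$-stable Schubert divisors $\Sigma_i$. The $i$-th copy of $SL_2$ acts on $\mathcal B$ and normalizes $N^i$. Its lower triangular subgroup fixes $o$, and its orbit through $o$ is a line $\mathbb P^1_i$. The action identifies $N^i\times\mathbb P^1_i$ with $\mathcal B\setminus\bigcup_{j\ne i}\Sigma_j$.

For $J\subset I\setminus\{0\}$ write $N=N^J\rtimes N_J$, where $N_J$ is generated by the $x_j$ with $j\in J$. There is a proper projection $\mathcal B\to\mathcal B_J$ to the partial flag scheme. On open cells it is the projection $N=N^JN_J\to N^J$.

Let $M_J^\theta$ be the smooth scheme of based maps $(\mathbb P^1,\infty)\to(\mathcal B_J,o)$ of degree $\theta$. Put $M^\alpha=M_\emptyset^\alpha$; it is irreducible. A based map $\varphi$ has the form $\varphi(t)=n(t)o$, where $n(t)$ is a rational map to $N^J$ with $n(\infty)=1$. For $i\notin J$, let $Q_i(t)$ be the monic polynomial of degree $a_i$ with divisor $\varphi^*\Sigma_i$.

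### 2.2. Uhlenbeck spaces

A based map $\varphi$ is the same as a $G$-bundle $\mathcal F_\varphi$ of second Chern class $a_0$ on the plane with coordinates $t$ and $v=s^{-1}$, framed at infinity, together with a framed parabolic reduction along $v=0$. Let $\delta,\delta^\vee\in\mathbb N^I$ be the minimal imaginary root and coroot.

**(U1)** The space $\mathcal U_G^k$ is an irreducible affine variety with an action of $G\times GL_2$. It is stratified by $\operatorname{Bun}_G^{k-j}\times\operatorname{Sym}^j\mathbb A^2$. The open stratum is smooth and symplectic, and its complement has codimension at least $2$.

Each nonzero linear form $h$ on the plane gives a factorization morphism $\varpi_h:\mathcal U_G^k\to\operatorname{Sym}^k\mathbb A^1$. These morphisms are compatible with $GL_2$, and
$$\varpi_h(\mathcal F,C)=\varpi_h(\mathcal F)+h(C),\qquad \varpi_t(\mathcal F_\varphi)=\operatorname{div}Q_0 .$$

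**(U2)** The space $\mathcal U_J^\theta$ is the closure of $M_J^\theta$ in the product of $\mathcal U_G^{a_0}$ with the scheme of based quasi-maps to $\mathcal B_J$. It is affine of finite type, and $M_J^\theta$ is open in it.

The Plücker polynomials of a based map are monomials in the $Q_i$ times matrix coefficients of $n(t)$. Thus $\mathbb C[\mathcal U_J^\theta]$ is the ring of functions on $M_J^\theta$ generated by:

- the coefficients of the $Q_i$;
- the Laurent coefficients at $t=\infty$ of $f(n(t))$, for $f\in\mathbb C[N^J]$;
- the functions pulled back from $\mathcal U_G^{a_0}$.

**(U3)** The points of $Z^\alpha$ are the triples $(\varphi,D,C)$ in which $\varphi\in M^\beta$, $D=(D_i)$ is an effective $I$-coloured divisor on $\mathbb A^1$, and $C$ is an effective zero-cycle on $\{v\neq0\}$, with
$$\alpha=\beta+\deg D+(\deg C)\delta^\vee .$$
The underlying quasi-map is $\varphi$ with defect $D+\delta^\vee t(C)$. The image in $\mathcal U_G^{a_0}$ is $(\mathcal F_\varphi,\ C+D_0\times\{0\})$.

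### 2.3. Three families of functions

The grading comes from rescaling $t$ and from the affine maximal torus. We normalize it so that roots of the $Q_i$ have degree $q$ and $\chi_i$ has degree $z_i$. The coordinate $v$ then has degree $z^\delta$.

Choose a basis $\{b\}$ of root vectors for the positive part of the affine Lie algebra. Let $\gamma_b$ be the root of $b$, and let $\xi_b$ be the corresponding exponential coordinate on $N$. Define regular functions on $Z^\alpha$ as follows.

- For $k\ge1$, let $\pi_{i,k}$ be the $k$-th power sum of the roots of $Q_i$. It has degree $q^k$.
- For $k\ge1$, let $\xi_{b,k}$ be the coefficient of $t^{-k}$ in $\xi_b(n(t))$. It has degree $q^kz^{\gamma_b}$.
- The $d$-th power sum of $\varpi_{xt+x'v}$ is regular in $(x,x')\neq0$ and homogeneous of degree $d$. It is therefore a polynomial $\sum_{k+l=d}\binom dk x^kx'^{\,l}\kappa_{k,l}$. We use the coefficients $\kappa_{k,l}$ with $k\geq0$ and $l\ge1$. They have degree $q^kz^{l\delta}$.

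Let $\mathcal A_\alpha\subset\mathbb C[Z^\alpha]$ be the subalgebra these functions generate. By (U1) and (U3),
$$
\begin{aligned}
\xi_{b,k}(\varphi,D,C)&=\xi_{b,k}(\varphi),\\
\kappa_{k,l}(\varphi,D,C)&=\kappa_{k,l}(\varphi)+\textstyle\sum_Ct^kv^l,\\
\pi_{i,k}(\varphi,D,C)&=\pi_{i,k}(\varphi)+\textstyle\delta_i^\vee\sum_Ct^k+\sum_{D_i}t^k.
\end{aligned}\tag{1}
$$

## 3. A normal ring containing $\mathbb C[Z^\alpha]$

### 3.1. Gluing and coordinates

**Lemma 1.** *Let $Y$ be an affine variety. Let $Q^{(1)},\dots,Q^{(m)}\in\mathbb C[Y][t]$ be monic with pairwise invertible resultants. Let $n_k$ be a morphism from $\{Q^{(k)}\ne0\}\subset Y\times\mathbb A^1$ to $N$.*

*There is a unique $N$-valued map $n$, regular on $Y\times\mathbb P^1$ away from the zeros of the $Q^{(k)}$, such that $n(\infty)=1$ and each $nn_k^{-1}$ is regular near $\{Q^{(k)}=0\}$.*

*If each $n_ko$ extends to $Y\times\mathbb A^1$, then $no$ extends to a family of based maps. Near $\{Q^{(k)}=0\}$, its intersections with the $\Sigma_i$ and the principal parts of the $\chi_i(n)$ are those of $n_k$.*

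*Proof.* If $n$ and $n'$ are two solutions, then $n'n^{-1}$ is regular on $Y\times\mathbb P^1$, hence equal to $1$.

For existence, write $N$ as an inverse limit of central extensions by vector groups. Lift a solution through one such extension, using a section of varieties that preserves $1$. The failure of the $k$-th condition is then a vector-valued principal part along $Q^{(k)}=0$. By partial fractions, one central factor equal to $1$ at infinity cancels all these principal parts.

The last assertions follow from $no=(nn_k^{-1})n_ko$. ∎

Let $\Omega=\{(i,r):i\in I,\ 1\le r\le a_i\}$, ordered lexicographically. We call $i$ the colour of $p=(i,r)$. Put
$$W=\prod_iS_{a_i},\qquad S=\mathbb C[w_p:p\in\Omega],\qquad \operatorname{disc}=\prod_{p\ne p'}(w_p-w_{p'}),\qquad S^\circ=S[\operatorname{disc}^{-1}].$$
We regard the $w_{(i,r)}$ as the roots of $Q_i$. Where $\operatorname{disc}\neq0$, set
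$$y_p=\operatorname{Res}_{t=w_p}\chi_i(n(t))\qquad(p\text{ of colour }i).$$

**Lemma 2.** *These coordinates identify $\mathbb C[Z^\alpha][\operatorname{disc}^{-1}]$ with $S^\circ[y]^W$.*

*Proof.* By (U3), a point with $\operatorname{disc}\ne0$ has $C=0$. Each $w_p$, of colour $i$, belongs either to $D_i$ or to $\varphi^*\Sigma_i$. In the first case $y_p=0$. In the second case, $\varphi$ takes values in $N^i\times\mathbb P^1_i$ near $w_p$ and meets $\Sigma_i$ transversally. Hence $y_p\ne0$, and near $w_p$
$$n(t)=(\text{regular})\cdot x_i\bigl(y_p/(t-w_p)\bigr).$$
By Lemma 1, such local data come from exactly one based map. Our coordinates therefore give a bijection onto $\operatorname{Spec}S^\circ[y]^W$.

This bijection is a morphism. Indeed $y_p=P_i(w_p)/Q_i'(w_p)$, where the polynomial $P_i=Q_i\chi_i(n)$ has regular coefficients by (U2). The source is irreducible and the target is smooth, so it is an isomorphism by Zariski's main theorem. ∎

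### 3.2. Valuations along the diagonals

Fix an ordered pair $p\ne p'$ of colours $i,j$, and put $\epsilon=w_p-w_{p'}$. Change the $y$-variables as follows:

- if $i\ne j$, replace $y_p$ by $u=y_p/\epsilon^{m_{ij}}$;
- if $i=j$, replace $y_p,y_{p'}$ by $u=y_p+y_{p'}$ and $u'=\epsilon y_p$.

Let $\nu_{pp'}$ be the order of vanishing along $\epsilon=0$ in the affine space whose coordinates are $w$ and the new variables. It is a valuation of $\mathbb C(w,y)$. On a polynomial in the new variables over $\mathbb C(w)$, it is the least $\epsilon$-order of a coefficient.

**Lemma 3.** *Every regular function $f$ on $M^\alpha$ satisfies $\nu_{pp'}(f)\ge0$.*

*Proof.* It suffices to extend the family of based maps with coordinates $(w,y)$ to an open subset of this affine space that meets $\epsilon=0$. We use Lemma 1. At each point other than $p,p'$ we take the local model from Lemma 2. We need one more model, with polynomial $(t-w_p)(t-w_{p'})$.

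If $i=j$, take
$$x_i\left(\frac{u(t-w_p)+u'}{(t-w_p)(t-w_{p'})}\right).$$
This defines a map to $\mathbb P^1_i$ wherever $u'(u'-\epsilon u)\neq0$. Its residues for $\epsilon\ne0$ are $y_p$ and $y_{p'}$.

If $i\ne j$, put $\tau=t-w_{p'}$. For $u,y_{p'}\neq0$ take
$$n_1=x_j(y_{p'}/\tau)\ x_i\bigl(u\tau^{m_{ij}}/(t-w_p)\bigr).$$
In $SL_2$ we have
$$\begin{pmatrix}1&y/\tau\\0&1\end{pmatrix}=k(y,\tau)\begin{pmatrix}\tau&0\\1/y&1/\tau\end{pmatrix},\qquad k(y,\tau)=\begin{pmatrix}0&y\\-1/y&\tau\end{pmatrix}.$$
In the $j$-th copy of $SL_2$, the lower triangular factor fixes $o$. It conjugates $x_i(c)$ to $x_i(\tau^{-m_{ij}}c)$, because $[f_j,e_i]=0$. Therefore
$$n_1o=k_j(y_{p'},\tau)\,x_i\bigl(u/(t-w_p)\bigr)o=k_j(y_{p'},\tau)\,k_i(u,t-w_p)\,o,$$
which is regular for all $t,w_p,w_{p'}$.

Suppose $\epsilon\ne0$. Near $w_p$, the definition of $n_1$ shows that the map meets only $\Sigma_i$, transversally. Near $w_{p'}$, the middle expression is a regular $N^j$-valued function applied to $k_j(y_{p'},\tau)o$. So there the map meets only $\Sigma_j$, transversally. The two residues are $u\epsilon^{m_{ij}}=y_p$ and $y_{p'}$, as required. ∎

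Define the graded ring
$$R_\alpha=\{f\in S^\circ[y]^W:\ \nu_{pp'}(f)\ge0\text{ for all }p\ne p'\},$$
where $y_p$ has degree $qz_i$ for $p$ of colour $i$. It is the intersection of a normal domain with valuation rings, so it is normal. Lemmas 2 and 3 give $\mathcal A_\alpha\subset\mathbb C[Z^\alpha]\subset R_\alpha$.

**Theorem C.** *For all $G$ and $\alpha$ we have $\mathcal A_\alpha=\mathbb C[Z^\alpha]=R_\alpha$. The character of this ring is $H_\alpha$.*

For example, let $G=SL_2$ and $\alpha=(1,1)$. Then $R_\alpha$ is generated by $w_0,w_1,y_0,y_1$ and $y_0y_1/(w_0-w_1)^2$. The last function has $q$-degree zero, so it is not a polynomial in Plücker coordinates. The functions $\kappa_{k,l}$ are therefore needed.

Theorem C is proved in §§4–6.

## 4. Leading terms

Order the monomials $y^\lambda$, $\lambda\in\mathbb N^\Omega$, lexicographically, with earlier variables larger. The leading exponent of a $W$-invariant polynomial is *dominant*, meaning weakly decreasing in each colour. Dominant exponents are exactly the tuples of partitions that occur in $H_\alpha$.

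Let $W_\lambda$ be the stabilizer of $\lambda$. Writing $i,j$ for the colours of $p,p'$, put
$$\Delta_\lambda=\prod_{p<p',\ i=j}(w_p-w_{p'})^{2\min(\lambda_p,\lambda_{p'})}\prod_{p<p',\ i\neq j}(w_p-w_{p'})^{-\min(m_{ij}\lambda_p,\ m_{ji}\lambda_{p'})}.$$
This function is $W_\lambda$-invariant, and $\Delta_\lambda y^\lambda$ has degree $z^{|\lambda|}q^{\deg\lambda}$.

**Lemma 4.** *If $f\in R_\alpha$ has leading term $f_\lambda y^\lambda$, then $f_\lambda\in S^{W_\lambda}\Delta_\lambda$.*

*Proof.* The coefficient $f_\lambda$ lies in $(S^\circ)^{W_\lambda}$. It remains to bound its order along each $\epsilon=w_p-w_{p'}$ with $p<p'$. For different colours, the required bound follows directly from $\nu_{pp'}(f)\geq0$ and $\nu_{p'p}(f)\ge0$.

Suppose the colours agree, and put $m=\lambda_{p'}\le\lambda_p$. Decompose $f$ according to the total degree in $y_p,y_{p'}$ and the exponents of all the other $y$-variables. Let $f'$ be the component containing $y^\lambda$. Then $\nu_{pp'}(f')\ge0$, and $f'$ is invariant under the transposition $(pp')$.

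Since $y^\lambda$ is leading, $y_{p'}^m$ divides $f'$. By symmetry, $f'=(y_py_{p'})^mf''$. Both $y_p$ and $y_{p'}$ have valuation $-1$, so $\nu_{pp'}(f'')\ge2m$. Thus all coefficients of $f''$ in the new variables have $\epsilon$-order at least $2m$. Substituting $u=y_p+y_{p'}$ and $u'=\epsilon y_p$ gives the same bound for $f_\lambda$. ∎

**Corollary 5.** *Let $A\subset R_\alpha$ be a subalgebra. Suppose that for every dominant $\lambda$ and every $g$ in a spanning set of $S^{W_\lambda}$, it contains an element $g\Delta_\lambda y^\lambda+(\text{lower terms})$. Then $A=R_\alpha$ and $\operatorname{ch}R_\alpha=H_\alpha$.*

*Proof.* By Lemma 4, we can subtract leading terms successively, which gives $A=R_\alpha$. The filtration by leading exponents has quotients $S^{W_\lambda}\Delta_\lambda y^\lambda$. Their characters are the summands of $H_\alpha$. ∎

We will use the following observation twice.

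$(*)$ *For dominant $\lambda$, the algebra $S^{W_\lambda}$ is generated by the symmetric polynomials in the sets $\{w_p: p\text{ has colour }i,\ \lambda_p\ge k\}$, for $i\in I$ and $k\ge0$.*

Indeed, differences of their power sums are the power sums of the blocks on which $\lambda$ is constant.

## 5. Theorem C in simply laced type

In this section $m_{ij}=m_{ji}$ for all $i,j$. This includes $G=SL_2$, where $m_{01}=2$.

### 5.1. Generators of $R_\alpha$

For $0\le\beta\le\alpha$, let $1_\beta\in\mathbb N^\Omega$ be the indicator function of $\{(i,r):r\le\beta_i\}$. Let $W_\beta$ be its stabilizer. For $g\in S^{W_\beta}$ put
$$E_{\beta,g}=\sum_{\sigma\in W/W_\beta}\sigma\bigl(g\,\Delta_{1_\beta}\,y^{1_\beta}\bigr).$$

**Lemma 6.** *The elements $E_{\beta,g}$ lie in $R_\alpha$ and generate it. Moreover, $\operatorname{ch}R_\alpha=H_\alpha$.*

*Proof.* Suppose $p,p'$ have different colours $i,j$. A coefficient of $E_{\beta,g}$ has a pole along $\epsilon=0$ only if its monomial contains $y_py_{p'}$. That pole has order at most $m_{ij}$. Hence $\nu_{pp'}(E_{\beta,g})\ge0$.

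Suppose the colours agree. Then all coefficients are regular along $\epsilon=0$. Terms containing both variables have a factor $\epsilon^2y_py_{p'}$, of valuation zero. Terms containing exactly one come in pairs, each a monomial in the other variables times
$$cy_p+c'y_{p'}=c'u+\frac{c-c'}{\epsilon}\,u',\qquad c'=(pp')c .$$
This has nonnegative valuation. So $E_{\beta,g}\in R_\alpha$.

Given a dominant $\lambda$, define $\beta_k$ for $k\geq1$ by letting $1_{\beta_k}$ be the indicator function of $\{p:\lambda_p\ge k\}$. Then $\lambda=\sum_k1_{\beta_k}$ and $\Delta_\lambda=\prod_k\Delta_{1_{\beta_k}}$. Taking $k=1,\dots,1+\max\lambda$, we get
$$\prod_kE_{\beta_k,g_k}=\Bigl(\prod_kg_k\Bigr)\Delta_\lambda y^\lambda+(\text{lower terms}).\tag{2}$$
By $(*)$, the products $\prod g_k$ span $S^{W_\lambda}$. Apply Corollary 5. ∎

In terms of the $\beta_k$, the character is
$$H_\alpha=\sum_{\alpha=\beta_0\ge\beta_1\ge\cdots}\ \prod_{k\ge1}\frac{z^{\beta_k}q^{(\beta_k,\beta_k)/2}}{(q)_{\beta_{k-1}-\beta_k}},$$
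summed over sequences that are eventually zero. Fixing $\beta_1$ gives the fermionic recursion of Theorem A(3).

### 5.2. Restriction maps

Let $\alpha'\ge\alpha$. Set the extra $y$-variables equal to zero, and then the extra $w$-variables. This operation is defined on the generators $E_{\beta,g}$ of $R_{\alpha'}$. It sends $E_{\beta,g}$ to zero if $\beta\not\le\alpha$, and otherwise to $E_{\beta,\bar g}$, where $\bar g$ is the specialization of $g$. Every element of $S^{W_\beta}$ occurs as some $\bar g$. We obtain a graded surjection
$$\rho:R_{\alpha'}\to R_\alpha .$$

Let $\mathcal P$ be the polynomial ring on the symbols $\pi_{i,k}$, $\xi_{b,k}$, $\kappa_{k,l}$, graded as in §2.3. Its graded pieces are finite-dimensional. Let $\operatorname{ev}_\alpha:\mathcal P\to R_\alpha$ be the evaluation map, whose image is $\mathcal A_\alpha$.

By the proof of Lemma 2, setting a $y$-coordinate to zero turns the corresponding point into a point of the defect $D$. Formula (1) therefore gives
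$$\rho\circ\operatorname{ev}_{\alpha'}=\operatorname{ev}_\alpha.\tag{3}$$

**Lemma 7.** $\bigcap_\alpha\ker\operatorname{ev}_\alpha=0$.

*Proof.* We first show that finitely many of the numbers $\xi_{b,k}(\varphi)$ can be prescribed arbitrarily, if $\varphi$ may have any degree. Such a prescription is given by a finite jet at $t=\infty$ of a map to a finite-dimensional quotient $N'$ of $N$, with value $1$ at $\infty$.

The group $N'$ is generated by the $x_i$. So some product map
$$\mathbb A^m\to N',\qquad (c_1,\dots,c_m)\mapsto x_{i_1}(c_1)\cdots x_{i_m}(c_m),$$
is dominant, and hence smooth at some point. Let $n_0\in N$ be the product at that point. By smoothness, the prescribed jet is the jet of
$$n(t)=n_0^{-1}x_{i_1}(c_1(t))\cdots x_{i_m}(c_m(t))$$
for suitable $c_r\in\mathbb C[t^{-1}]$, with $n(\infty)=1$. The map $n(t)o$ takes values in a finite-dimensional Schubert variety of $\mathcal B$, which is projective. So it extends over $t=0$ to a based map.

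Now let $f\in\mathcal P$ vanish on every $Z^\alpha$. Fix $\varphi$, and consider the finitely many variables occurring in $f$. The monomials $t^kv^l$ are linearly independent on $\{v\neq0\}$. By (1), varying $C$ therefore gives a Zariski dense set of values of the $\kappa$-variables. For each $C$, varying $D$ gives a dense set of values of the $\pi$-variables and changes no other variable.

Thus $f$ becomes the zero polynomial when we substitute $\xi_{b,k}=\xi_{b,k}(\varphi)$. By the first part of the proof, $f=0$. ∎

### 5.3. The dimension count

Let $A_\gamma(q)$ be the Kac polynomials of a quiver with $m_{ij}$ edges between $i$ and $j$. Hua's formula [Hua, Theorem 4.9], with $q$ replaced by $q^{-1}$ as in [MW], is
$$\sum_\lambda\frac{z^{|\lambda|}q^{\deg\lambda}}{\prod_ib(\lambda^i)}=\operatorname{Exp}\Bigl(\frac q{1-q}\sum_{\gamma>0}A_\gamma(q^{-1})z^\gamma\Bigr).$$
Here $\lambda$ runs over all $I$-tuples of partitions, and $\operatorname{Exp}$ is the plethystic exponential.

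For an affine quiver, $A_\gamma=1$ for positive real roots, $A_{l\delta}=q+\operatorname{rk}G$ for $l\geq 1$, and all other $A_\gamma$ vanish; see [Sch]. Each coefficient of $H_\alpha$ stabilizes as all $a_i\to\infty$. Hence
$$\lim_\alpha H_\alpha=(q)_\infty^{-|I|}\operatorname{Exp}\Bigl(\frac q{1-q}\sum_{\gamma>0\text{ real}}z^\gamma+\frac{q\operatorname{rk}G}{1-q}\sum_{l\ge1}z^{l\delta}+\frac1{1-q}\sum_{l\ge1}z^{l\delta}\Bigr).$$

This is exactly $\operatorname{ch}\mathcal P$. The prefactor counts the $\pi_{i,k}$. The first two sums count the $\xi_{b,k}$, since $l\delta$ has multiplicity $\operatorname{rk}G$. The last sum counts the $\kappa_{k,l}$.

Fix a degree. By (3), the kernels of the maps $\operatorname{ev}_{\alpha'}$ decrease as $\alpha'$ grows. By Lemma 7 and finite-dimensionality, $\operatorname{ev}_{\alpha'}$ is injective in this degree for large $\alpha'$. By Lemma 6 and the equality of characters, it is bijective in this degree for large $\alpha'$.

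Since $\rho$ is surjective, (3) shows that $\operatorname{ev}_\alpha$ is surjective in this degree for *every* $\alpha$. Thus $\mathcal A_\alpha=R_\alpha$, which proves Theorem C in simply laced type.

## 6. Theorem C in the remaining types

Realize $G$ as the fixed group of a pinned automorphism, of order $r\in\{2,3\}$, of a simply laced group $\tilde G$:
$$Sp_{2n}\subset SL_{2n},\quad Spin_{2n+1}\subset Spin_{2n+2},\quad F_4\subset E_6,\quad G_2\subset Spin_8 .$$
Put $r_i=r$ if the $i$-th simple root is short, and $r_i=1$ otherwise. The vertices of the affine diagram of $\tilde G$ can be labelled $(i,k)$, with $1\le k\le r_i$, so that $x_i(c)=\prod_k\tilde x_{(i,k)}(c)$ and the edges are exactly the following.

- If $i,j$ are adjacent and $r_i=r_j$, then $(i,k)$ is joined to $(j,k)$ for each $k$. Here $m_{ij}=m_{ji}=1$.
- If $i$ is short and adjacent to a long $j$, then every $(i,k)$ is joined to $(j,1)$. Here $m_{ij}=1$ and $m_{ji}=r$.

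Define $\tilde\alpha$ by $\tilde a_{(i,k)}=a_i$. The coordinates for $\tilde\alpha$ are $w_{p,k}$ and $y_{p,k}$, where $p\in\Omega$ has colour $i$ and $k\le r_i$. Let $\operatorname{res}$ be the substitution
$$w_{p,k}\mapsto w_p,\qquad y_{p,k}\mapsto y_p .$$
It is defined on $\tilde R_{\tilde\alpha}$, because the generators of Lemma 6 have poles only between adjacent colours.

**Step 1: $\operatorname{res}(\tilde R_{\tilde\alpha})\subset\mathcal A_\alpha$.** Induction of bundles gives a morphism $\mathcal B\to\tilde{\mathcal B}$ extending $N\subset\tilde N$. Write $\tilde\varphi$ for the based map induced by $\varphi$.

Apply Lemma 1 for $\tilde G$, with one local model
$$\prod_k\tilde x_{(i,k)}\bigl(y_{p,k}/(t-w_{p,k})\bigr)$$
for each $p\in\Omega$. The copies of $SL_2$ in such a product commute. So each model extends to a map into a product of projective lines, even if some of its points coincide. We obtain a family in $\tilde M^{\tilde\alpha}$ over the locus where all $y_{p,k}\ne0$ and $w_{p,k}\ne w_{p',k'}$ for $p\ne p'$.

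By uniqueness in Lemma 1, its member at $w_{p,k}=w_p$, $y_{p,k}=y_p$ is $\tilde\varphi$, where $\varphi$ has coordinates $(w,y)$. Thus $\operatorname{res}$ is pullback along $\varphi\mapsto\tilde\varphi$.

By §5, $\tilde R_{\tilde\alpha}$ is generated by the functions $\tilde\pi,\tilde\xi,\tilde\kappa$. We have $\tilde Q_{(i,k)}=Q_i$, so the $\tilde\pi$ pull back to the $\pi$. The $\tilde\xi$ pull back to linear combinations of the $\xi$. The embedding $G\subset\tilde G$ has Dynkin index one, so induction commutes with $\varpi_t$, and then with every $\varpi_h$ by $GL_2$-equivariance. Hence $\tilde\kappa_{k,l}$ pulls back to $\kappa_{k,l}$. This proves Step 1.

**Step 2: the image of $\operatorname{res}$ satisfies the hypothesis of Corollary 5.** Given a dominant $\lambda$, put
$$\tilde\lambda_{p,k}=\Bigl\lceil\frac{\lambda_p-k+1}{r_i}\Bigr\rceil\qquad(p\text{ of colour }i).$$
For fixed $p$ these nonnegative integers sum to $\lambda_p$ and differ by at most one. Each is a nondecreasing function of $\lambda_p$. So $\tilde\lambda$ is dominant, and for $p,p'$ of colours $i,j$,
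$$\sum_k\min(\tilde\lambda_{p,k},\tilde\lambda_{p',k})=\min(\lambda_p,\lambda_{p'})\quad\text{if }r_i=r_j,$$
$$\sum_k\min(\tilde\lambda_{p,k},\lambda_{p'})=\min(\lambda_p,r\lambda_{p'})\quad\text{if }r_i=r,\ r_j=1.$$
Consequently $\operatorname{res}\tilde\Delta_{\tilde\lambda}=\pm\Delta_\lambda$.

The terms of a generator $\tilde E_{\beta,g}$ are indexed by a choice of a subset in each colour $(i,k)$. After applying $\operatorname{res}$, the choice of all initial segments still gives a strictly larger monomial than any other choice. So the products (2) for $\tilde\lambda$ restrict to
$$\pm\operatorname{res}(g)\,\Delta_\lambda y^\lambda+(\text{lower terms}),$$
where $g$ runs through a spanning set of $\tilde S^{\tilde W_{\tilde\lambda}}$.

Finally, for $c\geq1$ the condition $\tilde\lambda_{p,k}\ge c$ is equivalent to $\lambda_p\ge r_i(c-1)+k$. By $(*)$, $\operatorname{res}$ maps $\tilde S^{\tilde W_{\tilde\lambda}}$ onto $S^{W_\lambda}$. This proves Step 2.

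Corollary 5 now gives $\mathcal A_\alpha=R_\alpha$ and $\operatorname{ch}R_\alpha=H_\alpha$. Theorem C is proved. ∎

## 7. Proof of Theorem A

Normality and part (3) follow from Theorem C and §5.1. We may assume $\alpha\neq0$. Put $X=Z^\alpha$. As in [BF14, BF17], we use a volume form and an equation of the boundary. We estimate discrepancies on an explicit birational model, in the spirit of [Be].

**The canonical divisor.** Let $X'=\{\operatorname{disc}\neq0\}$. By Lemma 2 it is smooth, and $\{\prod_p y_p=0\}$ is a normal crossing divisor in it. For $a_i>0$ let $\partial_i$ be the closure of $\{\prod_ry_{(i,r)}=0\}$, and put $\partial=\sum_i\partial_i$.

The normal ring $R_\alpha$ is the intersection of $\mathbb C[X']$ with the valuation rings of the $\nu_{pp'}$. Any family of discrete valuations defining a Krull domain contains its essential valuations [Ma, Theorem 12.3]. So every prime divisor of $X$ outside $X'$ is given by the restriction of some $\nu_{pp'}$.

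Consider the $W$-invariant form
$$\omega=\bigwedge_p\Bigl(dw_p\wedge\frac{dy_p}{y_p}\Bigr).$$
For a divisorial valuation $\nu$ of $\mathbb C(X)$ or of $\mathbb C(w,y)$, put $\ell(\nu)=1+\operatorname{ord}_\nu\omega$. If $\nu'$ extends $\nu$ with ramification index $e$, then $\ell(\nu')=e\,\ell(\nu)$.

An element of the inertia group of $\nu_{pp'}$ in $W$ fixes the hyperplane $w_p=w_{p'}$ pointwise. If the colours differ, it follows that $e=1$. In that case $\omega$ has order $0$.

If the colours agree, the transposition acts by $(\epsilon,u,u')\mapsto(-\epsilon,u,u'-\epsilon u)$, so $e=2$. In that case $\omega$ has order $1$, because modulo the $dw$'s
$$\frac{dy_p\wedge dy_{p'}}{y_py_{p'}}=\pm\frac{\epsilon\,du\wedge du'}{u'(\epsilon u-u')}.$$

In both cases the restricted valuation has $\ell=1$. Therefore
$$K_X=\operatorname{div}\omega=-\partial .$$

**A klt boundary.** Choose positive integers $d_i$, for $a_i>0$, with $d_im_{ij}=d_jm_{ji}$. Let $\lambda_p=d_i$ for $p$ of colour $i$, and put $F=\Delta_\lambda y^\lambda$. This function is $W$-invariant, and $\nu_{pp'}(F)=0$ for all $p\ne p'$. Hence $F\in R_\alpha$ and $\operatorname{div}F=\sum_i d_i\partial_i$.

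With $d=\max d_i$, put
$$\Theta=\sum_i(1-d_i/d)\,\partial_i .$$
Its coefficients lie in $[0,1)$, and $K_X+\Theta=-\frac1d\operatorname{div}F$ is $\mathbb Q$-Cartier. A divisorial valuation $\nu$ centred on $X$ has log discrepancy
$$\ell(\nu)+\nu(F)/d$$
with respect to $(X,\Theta)$. We claim that this is positive.

If the centre of $\nu$ meets $X'$, the claim holds because $X'$ is smooth and $\Theta$ has normal crossings there.

Otherwise, an extension $\nu'$ of $\nu$ to $\mathbb C(w,y)$ satisfies $\nu'(w_p-w_{p'})>0$ for some $p\neq p'$. It is nonnegative on $S$, so it has a centre on $V=\mathbb A^\Omega\times(\mathbb P^1)^\Omega$. On $V$ we have $\operatorname{div}\omega=-D_V$, where $D_V$ is the union of the divisors on which a $y$-coordinate is $0$ or $\infty$. The divisor $D_V+\{w_p=w_{p'}\}$ has simple normal crossings, so it defines a log canonical pair. This gives
$$\ell(\nu')\ge\nu'(w_p-w_{p'})>0 .$$
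Thus $\ell(\nu)>0$. Since $\nu(F)\ge0$, the claim follows.

So $(X,\Theta)$ is klt, and $X$ has rational singularities by [KM, Theorem 5.22]. This proves part (1).

**The Gorenstein criterion.** Suppose $m_{ij}=m_{ji}$ on the support of $\alpha$. Take all $d_i=1$. Then $\Theta=0$ and $K_X$ is principal. Being Cohen–Macaulay, $X$ is Gorenstein. Its discrepancies are integers greater than $-1$, so it is canonical.

Conversely, suppose that $k\partial$ is Cartier for some $k>0$. By Theorem C, $R_\alpha$ is positively graded by total degree in $q$ and the $z_i$, with degree zero part $\mathbb C$. The ideal of $k\partial$ is graded and invertible, hence principal. Let $f$ be a generator. Restricting to $X'$ shows that, up to a scalar,
$$f=\prod_py_p^k\ \prod_{p<p'}(w_p-w_{p'})^{k_{pp'}}$$
for some integers $k_{pp'}$.

The divisor $\partial$ does not meet the open set $M^\alpha$, so $f$ is invertible there. By Lemma 3 applied to $f^{\pm1}$, we have $\nu_{pp'}(f)=\nu_{p'p}(f)=0$. For different colours $i,j$ this says
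$$k_{pp'}+km_{ij}=0=k_{pp'}+km_{ji}.$$
Hence $m_{ij}=m_{ji}$. This proves part (2). ∎

## 8. Proof of Theorem B

Fix $J$ and $\theta$, and put $A=\mathbb C[\mathcal U_J^\theta]$. In this section $\alpha$ runs over the extensions of $\theta$ to $I$. We call $\alpha$ large if all $a_j$ with $j\in J$ are large.

### 8.1. Approximation by zastava spaces

On $Z^\alpha$ write $n(t)=n^J(t)\,n_J(t)$ according to $N=N^JN_J$. For a root vector $b$ of $N_J$, let $\eta_{b,k}$ be the coefficient of $t^{-k}$ in $\xi_b(n_J(t))$. Form the graded polynomial ring
$$B=A[\eta_{b,k},\ \pi_{j,k}:\ \gamma_b\in\Phi_J^+,\ j\in J,\ k\ge1].$$
By (U2), the projection $M^\alpha\to M_J^\theta$ induces a homomorphism $A\to\mathbb C[Z^\alpha]=R_\alpha$. Evaluating the new variables extends it to a graded homomorphism $\psi_\alpha:B\to R_\alpha$.

**Lemma 8.** *In each fixed degree, $\psi_\alpha$ is bijective for large $\alpha$.*

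*Proof.* The functions $\kappa_{k,l}$, and the $\pi_{i,k}$ with $i\notin J$, come from $A$. The $\xi_{b,k}$ are polynomials in the Laurent coefficients of $n^J(t)$ and $n_J(t)$. By Theorem C, $\psi_\alpha$ is surjective.

Adding to a point of $Z^\alpha$ a defect at $t=0$, with colours in $J$, changes none of the values of the generators of $B$. So the kernels decrease as $\alpha$ grows.

Their intersection is zero. Indeed, take any point $n^J(t)o$ of $M^\theta_J$ and any $n_J\in N_J(\mathbb C[t^{-1}])$ with $n_J(\infty)=1$. The rational lift $n^J(t)n_J(t)o$ extends to a based map to $\mathcal B$, because $\mathcal B\to\mathcal B_J$ is proper. This realizes arbitrary values of finitely many $\eta_{b,k}$ over the given point. Adding defects with colours in $J$ then gives a dense set of values of finitely many $\pi_{j,k}$, and changes no other generator. So an element of all the kernels has coefficients that vanish on $M_J^\theta$, and is zero.

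In a fixed degree, the dimension of $R_\alpha$ stabilizes, by the formula for $H_\alpha$. The decreasing kernels therefore stabilize in that degree, and so they are eventually zero. ∎

Since each $R_\alpha$ is a domain, $B$ and $A$ are domains. Lemma 8 also gives
$$\operatorname{ch}A\cdot(q)_\infty^{-|J|}\prod_{\gamma\in\Phi_J^+}\prod_{k\ge1}(1-q^kz^\gamma)^{-1}=\lim_\alpha H_\alpha=(q)_\infty^{-|J|}H_{J,\theta}.$$
This is the character formula of Theorem B.

### 8.2. Rational singularities

We use Kovács' criterion [Ko, Theorem 1]: if $Y\to\operatorname{Spec}A$ is a resolution and $A\to R\Gamma(Y,\mathcal O_Y)$ has a left inverse in the derived category, then $\operatorname{Spec}A$ has rational singularities. The hypothesis also gives normality. Taking $H^0$ makes $A$ a direct summand of its normalization, and the complementary summand is torsion, hence zero.

Choose a torus-equivariant resolution $Y\to\operatorname{Spec}A$. Choose a nonzero homogeneous $g\in A$ such that the resolution is an isomorphism over $\{g\ne0\}$. Form the triangle of graded complexes
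$$F^\bullet\xrightarrow{\ \iota\ }A\longrightarrow R\Gamma(Y,\mathcal O_Y).$$
We may take $F^\bullet$ to be a bounded above complex of finitely generated graded free $A$-modules. Then $\iota$ is given by a degree zero map $F^0\to A$. It suffices to show that $\iota$ is null-homotopic.

By Lemma 8, choose $\alpha$ such that $\psi_\alpha$ is bijective in the degree of $g$ and in the degrees of the generators of $F^0$ and $F^1$. Since $\psi_\alpha(g)\ne0$, the morphism $Z^\alpha\to\operatorname{Spec}A$ lifts to a rational map to $Y$. Resolving its graph gives a resolution $Y'\to Z^\alpha$ that maps to $Y$.

By Theorem A, $R\Gamma(Y',\mathcal O_{Y'})=R_\alpha$. So $A\to R_\alpha$ factors through $R\Gamma(Y,\mathcal O_Y)$, and the composite $F^\bullet\to R_\alpha$ is zero in the derived category. Since $F^\bullet$ is bounded above and free, there is an $A$-linear map $\sigma:F^1\to R_\alpha$ with
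$$\psi_\alpha\circ\iota=\sigma\circ d,$$
where $d:F^0\to F^1$ is the differential. Replacing $\sigma$ by its degree zero component, we may assume that it is graded.

By surjectivity in the degrees of the generators of $F^1$, lift $\sigma$ to a graded map $\tilde\sigma:F^1\to B$. By injectivity in the degrees of the generators of $F^0$, we have $\iota=\tilde\sigma\circ d$ as maps to $B$. Now compose with the retraction $B\to A$ that kills the polynomial variables. This gives a null-homotopy of $\iota$.

Hence $\mathcal U_J^\theta$ is normal and has rational singularities.

### 8.3. The space $\mathcal U_G^k$

By (U1), the symplectic form on $\operatorname{Bun}_G^k$ extends to a symplectic form on the smooth locus of $\mathcal U_G^k$. Its top power trivializes the canonical sheaf. As $\mathcal U_G^k$ is normal and Cohen–Macaulay, it is Gorenstein. A normal variety with rational Gorenstein singularities and a symplectic form on its smooth locus has symplectic singularities [Nam, Theorem 6]. This completes the proof of Theorem B. ∎
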